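\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}
\newcommand{\fre}{\mathfrak e}\newcommand{\frn}{\mathfrak n}
\newcommand{\fru}{\mathfrak u}
\newcommand{\ol}{\overline}\newcommand{\wt}{\widetilde}
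\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Freeness of the Hodge Generators of the Motivic Lie Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson's conjectures predict that the motivic Lie algebra of a number field
contains a free Lie algebra whose generators are dual to the real Deligne
cohomology of pure motives. We prove this unconditionally for Nori motives,
for all pure motives over every number field. By the same method, we determine
which mixed $\bbR$-Hodge structures are subobjects or quotients of the $n$-th
cohomology of an algebraic variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field, and let $\fru$ be the graded Lie algebra of the
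unipotent radical of Nori's motivic Galois group of $K$, with complex
coefficients. For a pure motive $M$, let $E(M)$ be the complexification of the
target of Beilinson's regulator. The operator $\delta$ which Deligne \cite{D3}
attaches to a mixed Hodge structure gives a canonical morphism
\[
	\fre:=\bigoplus_{M\text{ simple}}E(M)^\vee\otimes M\longrightarrow\fru,
\]
whose components we call the \emph{Hodge generators}. Beilinson's conjectures
\cite{Be1,Be2}, read in the category of mixed motives as in \cite[\S1]{D4},
assert that the regulators of extensions of $\bbQ$ by $M$ span $E(M)$, and that
$\Ext^2$ vanishes. The first assertion says that $\fre$ injects into
$\fru^{\mathrm{ab}}$, and the second says that $\fru$ is free. Together they
predict that the Hodge generators satisfy no Lie relation. Our aim is to prove
this prediction.

\begin{theorem}[=Theorem \ref{thm: free}]\label{thm: intro free}
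For any number field $K$, the homomorphism $\Lie(\fre)\to\fru$ from the free Lie
algebra on $\fre$ is injective.
\end{theorem}

For mixed Tate motives, the corresponding statement follows from Borel's theorem
(see \cite{DG}). The closest further result that we know is due to Brown
\cite{Br}. Working with systems of realizations, he constructed elements attached
to the odd Tate motives and to twists of the motives of cusp forms of level one,
and proved that they generate a free Lie algebra. He suggested that the same
should be possible for Rankin--Selberg products. Theorem \ref{thm: intro free}
covers all motives and all twists at once. In one respect it says less than these
results: we do not show that the Hodge generators are nonzero in
$\fru^{\mathrm{ab}}$, so we do not obtain the surjectivity of the regulator.

The article is organized as follows. In \S\ref{section: delta}, we show that in a
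variation of mixed Hodge structures, a homogeneous algebraic relation satisfied by
$\delta$ is also satisfied by suitable elements of the graded Lie algebra of the
monodromy group. This rests on the classical device of treating $z$ and $\ol z$ as
independent variables, which is used for instance in \cite{ACZ}. In
\S\ref{section: generators}, we define the Hodge generators. In
\S\ref{section: proof}, we use Lefschetz pencils to place any pure motive of
weights $\le-2$ freely, up to any given weight, inside such a monodromy Lie
algebra. Theorem \ref{thm: intro free} then follows by specialization.

In \S\ref{section: realization}, we turn to the problem of deciding which mixed
Hodge structures come from geometry. With rational coefficients, Griffiths
transversality shows that most do not. Arapura \cite{A2} realized arbitrary Hodge
numbers by geometric pure Hodge structures, which answers the question for pure
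$\bbR$-Hodge structures. Mixed $\bbR$-Hodge structures have continuous moduli.
Nevertheless, we will show that Deligne's bounds on the Hodge types
\cite[8.2.4]{D1} are the only restriction on subobjects and quotients of $H^n$.

\begin{theorem}[=Theorem \ref{thm: realization}]\label{thm: intro realization}
Let $n\geq1$. A mixed $\bbR$-Hodge structure is a subobject of $H^n(X,\bbR)$ for
some complex variety $X$ if and only if its types $(p,q)$ satisfy
$0\le p,q\le n$. One may take $X$ projective (resp.\ smooth) if and only if in
addition $p+q\le n$ (resp.\ $p+q\geq n$). The same statements hold for quotients.
In all cases $X$ may be chosen of dimension $n$ and defined over $\bbQ(i)$.
\end{theorem}

We will see in Proposition \ref{prop: summand} that Theorem
\ref{thm: intro realization} becomes false if subobjects are replaced by direct
summands.

\section{Deligne's operator and monodromy}\label{section: delta}

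In this section, we recall the operator $\delta$ and prove Proposition
\ref{prop: principle}, on which both theorems rest. We write $\Gr$ for the graded
object of the weight filtration. For a bigraded vector space $G$, we put
$G^{<0}:=\bigoplus_{p,q<0}G^{p,q}$.

\subsection{The operator $\delta$}

Let $(V,W,F,\ol F)$ be a mixed $\bbC$-Hodge structure. Then $G:=\Gr V$ is bigraded,
and we put $F_0^p:=\bigoplus_{r\geq p}G^{r,s}$ and
$\ol F_0^q:=\bigoplus_{s\geq q}G^{r,s}$.

\begin{proposition}[\cite{D3}; see also {\cite[\S2.2]{BHK}}]\label{prop: Deligne}
There is a unique pair $(\rho,\delta)$, where $\rho:V\to G$ is a splitting of $W$
and $\delta\in\End(G)^{<0}$, such that
\[
	\rho(F)=F_0,\qquad\rho(\ol F)=e^\delta\,\ol F_0 .
\]
The functor $V\mapsto(G,\delta)$ is an equivalence from mixed $\bbC$-Hodge
structures to finite dimensional bigraded spaces with an element of
$\End(G)^{<0}$. The operator $\delta$ is a derivation for tensor products.
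\end{proposition}

In the notation of \cite{BHK}, we have $e^\delta=t^{-2}$. By uniqueness,
exchanging $F$ and $\ol F$ replaces $\delta$ by $-\delta$.

We now fix $(V,W)$ and the Hodge numbers. Let $D$ and $\ol D$ be the varieties of
filtrations $F$ and $\ol F$ having the prescribed dimensions on each $\Gr_wV$. They
are smooth, and the mixed Hodge structures form a Zariski open subset
$\Omega\subset D\times\ol D$. The triples consisting of a bigrading of $G$ with
these Hodge numbers, a splitting $\rho$ and an operator $\delta$ form a smooth
variety. It maps bijectively, and hence isomorphically, to $\Omega$. Thus the
bigrading and $\delta$ are algebraic functions on $\Omega$.

\begin{definition}
We say that a subset of $\Omega$ is \emph{homogeneous} if it is stable under every
automorphism of $(V,W)$ which, for some $t\in\bbC^\times$, acts on each $\Gr_wV$
by $t^w$.
\end{definition}

\subsection{Variations of mixed Hodge structures}

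Let $\cH$ be a variation of mixed $\bbR$-Hodge structures on a connected complex
manifold $S$. Fix $y\in S$ and put $V:=\cH_y\otimes\bbC$. On the universal covering
we have a map $\wt S\to\Omega$ given by $z\mapsto(F_z,\ol F_z)$. Let
$\Gamma\subset\GL(V)$ be the Zariski closure of the monodromy group, and let
$\Gamma_u$ be the kernel of $\Gamma\to\GL(G)$. We put
\[
	\frn(\cH):=\Gr(\Lie\Gamma_u)\subset\End(G).
\]
This is a graded Lie subalgebra stable under $\Gamma$. We give $G$ the bigrading
at $y$.

\begin{proposition}\label{prop: principle}
Let $Z\subset\Omega$ be a homogeneous Zariski closed subset containing the image
of $\wt S$. For any $\xi\in\frn(\cH)\cap\End(G)^{<0}$, the set $Z$ contains a mixed
Hodge structure which induces the given bigrading of $G$ and has $\delta=\xi$.
\end{proposition}

\begin{proof}
Let $Z'$ be the Zariski closure of $Z$ in $D\times\ol D$. The map
$(z,z')\mapsto(F_z,\ol F_{z'})$ is holomorphic on the product of $\wt S$ with its
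complex conjugate. The preimage of $Z'$ is an analytic subset containing the
diagonal, which is totally real of maximal dimension. Hence the preimage is the
whole product. Letting $z'$ run through the points above $y$, we see that
$(F_y,g\ol F_y)\in Z'$ for all $g$ in the monodromy group, and therefore for all
$g\in\Gamma$. If $g\in\Gamma_u$, then this point lies in $Z'\cap\Omega=Z$.

We identify $V$ with $G$ by the splitting at $y$, so that $F_y=F_0$ and
$\ol F_y=e^\delta\ol F_0$. For $k\geq1$, choose $\nu_k\in W_{-k}\Lie\Gamma_u$ whose
leading term is the component of $\xi$ of weight $-k$. Put
$g_t:=\exp(\sum_kt^k\nu_k)\in\Gamma_u$, and let $\lambda_t$ act on $\Gr_wV$ by
$t^w$. Then $Z$ contains
\[
	\lambda_t(F_y,g_t\ol F_y)
	=\bigl(F_0,\ (\lambda_tg_t\lambda_t^{-1})(\lambda_te^\delta\lambda_t^{-1})\ol F_0\bigr).
\]
Conjugation by $\lambda_t$ multiplies an endomorphism of weight $-j$ by $t^{-j}$.
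Hence this point tends to $(F_0,e^\xi\ol F_0)$ as $t\to\infty$.
\end{proof}

The extensions $W_w\cH/W_{w-2}\cH$ of local systems together define a class
\[
	e(\cH)\in H^1(S,\Gr_{-1}\End\cH),
\]
which is functorial in $\cH$. We say that a local subsystem \emph{carries} a
cohomology class if the class comes from the cohomology of that subsystem.

\begin{lemma}\label{lem: carries}
If the local system $\Gr\cH$ is semisimple, then $\frn(\cH)_{-1}$ carries $e(\cH)$.
\end{lemma}

\begin{proof}
Choose a splitting of $W$, and write $\gamma\in\Gamma$ as
$(1+u(\gamma)+\cdots)\Gr(\gamma)$ with $u(\gamma)$ of weight $-1$. Then $u$ is an
algebraic cocycle representing $e(\cH)$, and $u(\Gamma_u)=\frn(\cH)_{-1}$. Modulo
this subspace, $u$ is a cocycle of the reductive group $\Gamma/\Gamma_u$, hence a
coboundary.
\end{proof}

\section{The Hodge generators}\label{section: generators}

In this section, we list the properties of Nori motives that we use, and give the
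precise form of Theorem \ref{thm: intro free}.

\subsection{Nori motives and motivic local systems}

Let $\cM(K)$ be the category of Nori motives over $K$ with rational coefficients
\cite{HM}. For a smooth geometrically connected curve $S$ over $K$, let $\cM(S)$ be
the category of motivic local systems, that is, of shifted perverse Nori motives
whose Betti realization is a local system. The following facts are proved in
\cite{A1}, \cite[Chapter 10]{HM}, \cite{IM}, \cite{Te} and \cite{Tu}.
\begin{enumerate}
\item The categories $\cM(K)$ and $\cM(S)$ are tannakian. They have an exact weight
filtration compatible with tensor products, and their pure objects are semisimple.
Any pure object of $\cM(K)$ is a direct summand of a finite sum of motives
$H^i(X)(j)$ with $X$ smooth and projective.
\item The derived categories of perverse Nori motives admit the six operations. In
particular, $\cE\in\cM(S)$ has fibers $\cE_y\in\cM(K)$ for $y\in S(K)$, and
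geometric cohomology objects $H^i(S,\cE)\in\cM(K)$.
\item For each embedding $\sigma:K\to\bbC$, there is a realization
$\cE\mapsto\cE_\sigma$ in graded polarizable variations of mixed Hodge structures
on $S_\sigma(\bbC)$. There is also an $\ell$-adic realization. These functors are
exact and faithful, and are compatible with (1) and (2).
\end{enumerate}
We normalize the weights in $\cM(S)$ to be those of the fibers, and we regard
objects of $\cM(K)$ as constant objects of $\cM(S)$. By a \emph{class} in a motive
$H$ we mean a morphism $\bbQ\to H$. For $\cH\in\cM(S)$, the connecting morphisms
define $e(\cH)$ as a class in this sense. The local system underlying a pure object
is semisimple, since it is polarizable.

\subsection{Definition of the Hodge generators}

Let $\cP(K)\subset\cM(K)$ be the category of direct sums of pure motives. Let
$\cP(K)_\bbC$ be the semisimple category obtained by extending the scalars to
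$\bbC$ and adding direct summands. An object $M$ of $\cP(K)_\bbC$ has bigraded
complex realizations $M_\sigma$. Complex conjugation of points induces
$\bbC$-linear isomorphisms $F_\infty:M_\sigma\to M_{\ol\sigma}$, which exchange
the types $(p,q)$ and $(q,p)$.

\begin{definition}
We put
\[
	E(M):=\Bigl\{(m_\sigma)\in\bigoplus_{\sigma:K\to\bbC}M_\sigma^{<0}
	\Bigm|F_\infty m_\sigma=-m_{\ol\sigma}\Bigr\},
	\qquad\fre:=\bigoplus_ME(M)^\vee\otimes M,
\]
where the last sum is over the isomorphism classes of simple objects of
$\cP(K)_\bbC$.
\end{definition}

If $X$ is smooth projective and $M=H^i(X)(j)$ has weight $\le-2$, then $E(M)$ is
the complexification of the real Deligne cohomology
$H^{i+1}_{\mathcal D}(X\otimes_\bbQ\bbR,\bbR(j))$. The ind-object $\fre$ has
weights $\le-2$, and it is characterized by
\begin{equation}\label{eq: universal}
	\Hom(\fre,A)=E(A)\qquad\text{for }A\in\cP(K)_\bbC .
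\end{equation}

Let $H\in\cM(K)$. Since $F_\infty$ exchanges $F$ and $\ol F$, the operators $\delta$
of the mixed Hodge structures $H_\sigma$ form an element
$\delta(H)\in E(\End\Gr H)$. If $H$ is an extension of $\bbQ$ by $M$, then this is
the regulator of $H$ up to a constant factor. By \eqref{eq: universal}, we obtain a
morphism of algebras
\begin{equation}\label{eq: action}
	T(\fre)\longrightarrow\End\Gr H,
\end{equation}
where $T$ denotes the tensor algebra.

The realization $\fru_\sigma$ of the pro-object $\fru$ consists of the
endomorphisms of the functor $H\mapsto\Gr H_\sigma$ which lower the weights and are
derivations for tensor products. Since $\delta$ is such an endomorphism, the maps
$\fre\to\End\Gr H$ come from a single morphism $\fre\to\fru$.

\begin{theorem}\label{thm: free}
The intersection of the kernels of \eqref{eq: action} for $H\in\cM(K)$ is zero. In
particular, $\Lie(\fre)\to\fru$ is injective.
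\end{theorem}

Here $T(\fre)$ and $\Lie(\fre)\subset T(\fre)$ are not completed. We will give the
proof at the end of \S\ref{section: proof}. Restricting to $\fre$, we obtain a
version of the surjectivity of the regulator in which iterated extensions are
allowed.

\begin{corollary}
For any simple $M$, the space $E(M)$ is spanned by the images of $\delta(H)$ under
the morphisms $\End\Gr H\to M$, where $H$ runs through $\cM(K)$.
\end{corollary}

\begin{proof}
A nonzero linear form on $E(M)$ vanishing on these images would give a copy of $M$
in $\fre$ lying in the kernel of every \eqref{eq: action}.
\end{proof}

\section{The proof of freeness}\label{section: proof}

The main goal of this section is the following proposition, from which we will
deduce Theorem \ref{thm: free}.

\begin{proposition}\label{prop: crucial}
Let $P\in\cP(K)$ have weights $\le-2$, and let $m\geq1$. There exist a dense open
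subset $S\subset\bbP^1_K$, an object $\cH\in\cM(S)$ and a morphism
$\varphi:P\to A:=H^0(S,\End\Gr\cH)$ with the following properties.
\begin{enumerate}
\item The induced morphism of algebras $T(P)\to A$ is injective in weight $-m$.
\item We have $\varphi(P_\sigma)\subset\frn(\cH_\sigma)$ for every $\sigma$.
\end{enumerate}
\end{proposition}

\subsection{The carrier of a class}

We first show that the smallest local system carrying a class is motivic.

\begin{lemma}\label{lem: carrier}
Let $\cG\in\cM(S)$ be semisimple, and let $c$ be a class in $H^1(S,\cG)$. There is
a subobject $\langle c\rangle\subset\cG$ whose realization at each $\sigma$ is the
smallest complex local subsystem carrying $c$. For a morphism $f:\cG\to\cG'$ of
semisimple objects, we have $f\langle c\rangle=\langle fc\rangle$.
\end{lemma}

\begin{proof}
Let $I$ be the kernel of the morphism $H^0(S,\End\cG)\to H^1(S,\cG)$ given by
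$a\mapsto ac$, and let $\langle c\rangle$ be the kernel of
$\cG\to I^\vee\otimes\cG$. In each realization, $I$ is a left ideal of a semisimple
algebra, so it is generated by an idempotent $\varepsilon$. Then
$\langle c\rangle=\ker\varepsilon$, which carries $c$ since $\varepsilon c=0$. If a
subsystem carries $c$, then a projector with this kernel lies in $I$, so the
subsystem contains $\langle c\rangle$.

For the last assertion, $f\langle c\rangle$ carries $fc$. Conversely,
$f^{-1}\langle fc\rangle$ carries $c$, because $\cG/f^{-1}\langle fc\rangle$ is a
direct summand of $\cG'/\langle fc\rangle$.
\end{proof}

\subsection{Pure motives in free Lie algebras}

In this subsection, we embed the constant object $P$ into the free Lie algebra on a
local system of weight $-1$. We use the theory of Lefschetz pencils as in
\cite[\S5]{D2} and \cite{Ka}.

\begin{lemma}\label{lem: pencil}
Let $N\in\cM(K)$ be pure of weight $0$. There exist a dense open subset
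$S_0\subset\bbP^1_K$ and a pure object $\cV_0\in\cM(S_0)$ of weight $-1$, with a
surjection $\cV_0\otimes\cV_0\to\bbQ(1)$ and an injection $N\to H^1(S_0,\cV_0)$,
such that the monodromy group of $\cV_0$ is absolutely irreducible, nontrivial, and
generated by unipotent local monodromies.
\end{lemma}

\begin{proof}
After multiplying varieties by projective spaces, we find $a\geq1$ and a smooth
projective scheme $X$ with $N\subset H^{2a-2}(X)(a-1)$. Embed $X$ in $\bbP^r$ with
$r>2a$, so that all its components have codimension $>a$. By the blow-up formula,
the hard Lefschetz theorem and semisimplicity, the primitive cohomology in degree
$2a$ of the blow-up of $\bbP^r$ along $X$ is isomorphic to $H^{2a-2}(X)(-1)$. Let
$Y$ be a smooth linear section of dimension $2a$ of this blow-up. By the weak
Lefschetz theorem, $N$ embeds in $H^{2a}_{\mathrm{prim}}(Y)(a)$.

Choose a Lefschetz pencil $f:\wt Y\to\bbP^1_K$ of hypersurface sections $Y_t$, of
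degree so large that the vanishing cycles are nonzero. Let $S_0$ be the set of
regular values, and let $\cV_0$ be the vanishing part of $R^{2a-1}f_*\bbQ(a)$. The
cup product and Picard--Lefschetz theory give the assertions on the pairing and on
the monodromy.

A primitive class $\alpha$ vanishes on the smooth fibers. The Leray spectral
sequence therefore gives a morphism
\[
	H^{2a}_{\mathrm{prim}}(Y)(a)\longrightarrow
	H^1(S_0,\cV_0)\oplus\bigl(H^1(S_0)\otimes H^{2a-1}(Y)(a)\bigr).
\]
Its second component is zero, since the target has weight $1$. Suppose that
$\alpha$ is in the kernel. Since $S_0$ is affine, the pull-back of $\alpha$ to
$\wt Y$ is supported on the singular fibers $Y_s$. The specialization
$H_{2a}(Y_t)\to H_{2a}(Y_s)$ is surjective, because the vanishing cycle is nonzero.
Hence $\alpha$ is in the image of the Gysin map $H^{2a-2}(Y_t)\to H^{2a}(Y)$. This
image meets the primitive part in zero, so $\alpha=0$.
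\end{proof}

\begin{lemma}\label{lem: Lie}
Let $P\in\cP(K)$ have weights $\le-2$. There exist a dense affine open subset
$S\subset\bbP^1_K$, a pure object $\cL\neq0$ of weight $-1$ in $\cM(S)$, a class
$c$ in $H^1(S,\cL)$ with $\langle c\rangle=\cL$, and a morphism $P\to\Lie(\cL)$
such that $T(P)\to T(\cL)$ is injective.
\end{lemma}

\begin{proof}
Let $C$ be the elliptic curve $v^2=u^3-2$, on which the point $z_0=(3,5)$ has
infinite order. Let $\pi:C\to\bbP^1$ be the coordinate $u$, and let $\chi$ be the
anti-invariant part of $\pi_*\bbQ$. Writing $P_w$ for the part of weight $w$, we put
\[
	P':=\bigoplus_{k\geq0}P_{-2-k}\otimes H^1(C)^{\otimes k},
	\qquad N:=P'^\vee(1)\oplus\bbQ .
\]
Then $N$ is pure of weight $0$. Let $\cV_0$ be given by Lemma \ref{lem: pencil},
let $\cV_1$ be its pull-back by the map $z\mapsto\pi(z+z_0)$, and put
$\cV:=\pi_*\cV_1$. Let $S$ be a dense affine open subset over which $\pi$ is
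\'etale and $\cV$ is defined. Pull-back by a dominant map of curves is injective on
$H^1$, so
\begin{equation}\label{eq: injections}
	N\subset H^1(S,\cV),\qquad H^1(C)\subset H^1(S,\chi).
\end{equation}
The pairing on $\cV_1$ gives a surjection
\begin{equation}\label{eq: pairing}
	\cV\otimes\cV\longrightarrow\pi_*\bbQ(1)=\bbQ(1)\oplus\chi(1).
\end{equation}

We claim that the local system $\cV$ is absolutely irreducible. The monodromy group
of $\cV_0$ has connected Zariski closure, so $\cV_1$ is absolutely irreducible. The
points where $\cV_1$ has nontrivial local monodromy form a nonempty finite set
stable under $z\mapsto-z-2z_0$. This set is not stable under $z\mapsto-z$, since
otherwise it would be stable under translation by $2z_0$. Hence $\cV_1$ is not
isomorphic to $[-1]^*\cV_1$, and the claim follows from Mackey's criterion.

Put $\cL_1:=\cV\otimes N^\vee$, $\cL_2:=\chi\otimes H^1(C)^\vee$ and
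$\cL:=\cL_1\oplus\cL_2$. Let $c$ be the class given by \eqref{eq: injections}. Any
irreducible quotient of the complex local system $\cL$ is obtained by contracting
with a nonzero vector of $N$ or of $H^1(C)$. The image of $c$ in its cohomology is
that vector, which is nonzero. Hence $\langle c\rangle=\cL$.

By \eqref{eq: pairing} and semisimplicity, we have
\[
	\textstyle\bigwedge^2\cL_1\supset\cV\otimes\cV\otimes P'(-1)\supset P'\oplus(P'\otimes\chi).
\]
Since $\chi^{\otimes2}=\bbQ$, it follows that
$\cL_2^{\otimes k}\otimes\bigwedge^2\cL_1$ contains
$(H^1(C)^\vee)^{\otimes k}\otimes P'$, and hence contains $P_{-2-k}$. It remains to
show that the morphism
\[
	\bigoplus_{k\geq0}\cL_2^{\otimes k}\otimes{\textstyle\bigwedge^2}\cL_1\to\Lie(\cL),
	\qquad b_1\otimes\cdots\otimes b_k\otimes(a\wedge a')\mapsto[b_1,[\cdots[b_k,[a,a']]\cdots]]
\]
induces an injection of its tensor algebra into $T(\cL)$. The summands of $T(\cL)$
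are indexed by words in the letters $1,2$. We order the words of each length
lexicographically, with $2>1$. On the summand of the source indexed by
$(k_1,\ldots,k_r)$, the leading component of our map is the natural injection into
the summand indexed by $2^{k_1}11\cdots2^{k_r}11$. These words are distinct, which
gives the injectivity.
\end{proof}

\subsection{Iterated extensions}

We keep $S$, $\cL$ and $c$ as in Lemma \ref{lem: Lie}. The next lemma is a variant
of Beilinson's cohomological construction of the unipotent fundamental group (see
\cite[\S3]{DG}). Closely related results on extensions of motivic local systems are
due to Jacobsen \cite{J}.

Put $\cC_j:=(\cL^\vee)^{\otimes j}$ and $\cC_{\le k}:=\bigoplus_{0\le j\le k}\cC_j$.
Contraction with the first factor gives a morphism $\cL\to\End(\cC_{\le k})$, which
is injective for $k\geq1$.

\begin{lemma}\label{lem: chain}
For any $k\geq0$, there exist $\cH\in\cM(S)$ of weights $\le k$ and an injection
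$\cC_{\le k}\to\Gr\cH$ such that the image of $e(\cH)$ in
$H^1(S,\Hom(\cC_{\le k},\Gr\cH))$ is equal to the image of $c$.
\end{lemma}

\begin{proof}
For $k=0$ we take $\cH=\bbQ$. Suppose that $\cH$ is given for $k$, and put
$\cE:=\Hom(\cC_{k+1},\cH)$, which has weights $\le-1$. Contraction embeds $\cL$ in
$\Gr_{-1}\cE$ as a direct summand, so $c$ gives a nonzero class $c'$ in
$H^1(S,\Gr_{-1}\cE)$.

Choose $x\in S(K)$, and let $j:S\setminus\{x\}\to S$ be the inclusion. Since $S$ is
an affine curve, the cohomology of $j_!j^*\cE$ is concentrated in degree $1$, and
the morphisms
\[
	H^1(S,j_!j^*\cE)\longrightarrow H^1(S,\cE)\longrightarrow H^1(S,\Gr_{-1}\cE)
\]
are surjective. Put $Q:=W_0H^1(S,j_!j^*\cE)$. Adjunction gives a morphism
$Q[-1]\to j_!j^*\cE\to\cE$, and hence an extension
\[
	0\longrightarrow\cE\longrightarrow\cJ\longrightarrow Q\longrightarrow0
\]
in $\cM(S)$, whose connecting morphism $Q\to H^1(S,\cE)$ is the natural one. By
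the naturality of connecting morphisms, the two composites
\[
	Q\to\Gr_0Q\xrightarrow{\,e(\cJ)\,}H^1(S,\Gr_{-1}\cJ),\qquad
	Q\to H^1(S,\Gr_{-1}\cE)\hookrightarrow H^1(S,\Gr_{-1}\cJ)
\]
agree. Since $W_0$ is exact, their image contains $c'$. As $\Gr_0Q$ is semisimple,
there is a nonzero class $q$ in $\Gr_0Q$ which $e(\cJ)$ maps to $c'$.

Let $\cH'$ be the push-out of $\cJ\otimes\cC_{k+1}$ along the evaluation
$\cE\otimes\cC_{k+1}\to\cH$. It is an extension of $Q\otimes\cC_{k+1}$ by $\cH$,
and $q$ embeds $\cC_{k+1}$ in $\Gr_{k+1}\cH'=\Gr_0Q\otimes\cC_{k+1}$. The
functoriality of $e$ for $\cH\to\cH'$ gives the required equality on $\cC_{\le k}$.
Its functoriality for $\cJ\otimes\cC_{k+1}\to\cH'$ gives the equality on
$\cC_{k+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: crucial}]
Let $\cH$ be given by Lemma \ref{lem: chain} for $k=m$. By Lemma
\ref{lem: carrier}, restriction to $\cC_{\le m}$ maps $\langle e(\cH)\rangle$ onto
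$\langle c\rangle=\cL$. Choose a section $\cL\to\langle e(\cH)\rangle$. It induces
a morphism of algebras $T(\cL)\to\End\Gr\cH$, under which $T(\cL)$ preserves
$\cC_{\le m}$ and acts on it by contraction. This morphism is injective on
$\cL^{\otimes m}$, because $\cL^{\otimes m}\to\Hom(\cC_m,\cC_0)$ is an isomorphism.

Since $P$ is constant, the composite $P\to\Lie(\cL)\to\End\Gr\cH$ factors through a
morphism $\varphi:P\to A$. Property (1) follows from Lemma \ref{lem: Lie}. By
Lemmas \ref{lem: carries} and \ref{lem: carrier}, the Lie algebra
$\frn(\cH_\sigma)$ contains the fiber of $\langle e(\cH)\rangle_\sigma$. It
therefore contains the image of $\Lie(\cL)$, which gives (2).
\end{proof}

\subsection{Specialization}

We first assume that $K$ is totally imaginary. Let $\Phi$ contain one embedding from
each conjugate pair, so that $E(M)=\bigoplus_{\sigma\in\Phi}M_\sigma^{<0}$. For a
dense open subset $S\subset\bbP^1_K$, we put
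$S_\infty:=\prod_{\sigma\in\Phi}S_\sigma(\bbC)$.

\begin{lemma}\label{lem: generic}
Let $P\in\cP(K)$, and let $\cA'\in\cM(S)$ satisfy $H^0(S,\cA')=0$. Then the points
$y\in S(K)$ with $\Hom(P,\cA'_y)=0$ are dense in $S_\infty$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the image of the arithmetic fundamental group of $S$ acting on the
$\ell$-adic realization of $P\oplus\cA'$. For $y$ outside a thin subset of $S(K)$,
the decomposition group at $y$ maps onto $\Pi$, by Serre's form of the Hilbert
irreducibility theorem for $\ell$-adic Lie groups \cite[\S10.6]{S1}. For such $y$,
the realization of any morphism $P\to\cA'_y$ is $\Pi$-equivariant. Its image is
fixed by the geometric fundamental group, hence is zero. Finally, the complement of
a thin subset of $\bbP^1(K)$ is dense in $\prod_{v\mid\infty}\bbP^1(K_v)$
\cite[\S3.5]{S2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: free}]
Suppose that $K$ is totally imaginary, and that a simple subobject
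$\Theta\subset T(\fre)$ of weight $-m$ lies in the kernel of every
\eqref{eq: action}. Then $m\geq2$, and $\Theta\subset T(\fre')$ for a finite
partial sum $\fre'$ of $\fre$. Choose $P\in\cP(K)$ of weights $\le-2$ which contains
$\fre'$ in $\cP(K)_\bbC$. Let $S$, $\cH$ and $\varphi:P\to A$ be as in Proposition
\ref{prop: crucial}. We write $\End\Gr\cH=A\oplus\cA'$, where $H^0(S,\cA')=0$.

Let $Z_\Theta\subset E(A)=\Hom(\fre,A)$ be the set of morphisms whose extension
$T(\fre)\to A$ vanishes on $\Theta$. This set is Zariski closed. It is stable under
the automorphisms of the algebra $A$ which multiply the part of weight $w$ by $t^w$.

Let $\cH_\infty$ be the variation on $S_\infty$ given by the direct sum of the
pull-backs of the $\cH_\sigma$. Its monodromy group is the product of those of the
$\cH_\sigma$, so that $\frn(\cH_\infty)=\bigoplus_{\sigma\in\Phi}\frn(\cH_\sigma)$.
We use the notation of \S\ref{section: delta} for $\cH_\infty$. Taking the diagonal
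blocks and then projecting along $\cA'$, we obtain a linear map
\[
	\mathrm{pr}:\End(G)\longrightarrow\bigoplus_{\sigma\in\Phi}A_\sigma ,
\]
which preserves weights and is invariant under monodromy. The condition
$\mathrm{pr}(\delta)\in Z_\Theta$ defines a homogeneous Zariski closed subset
$Z\subset\Omega$.

Let $y$ be as in Lemma \ref{lem: generic}. Then the morphism
$\fre'\to\End\Gr\cH_y$ defined by $\delta(\cH_y)$ takes values in the subalgebra
$A$, and so agrees with the morphism defined by $\mathrm{pr}(\delta(\cH_y))$. By our
assumption on $\Theta$, we have $\mathrm{pr}(\delta(\cH_y))\in Z_\Theta$. Since such
points $y$ are dense, $Z$ contains the image of $\wt S_\infty$.

Now let $\xi\in E(A)$ be the composite $\fre\to\fre'\to P\to A$. It lies in
$\varphi(E(P))$, and hence in $\frn(\cH_\infty)\cap\End(G)^{<0}$ by Proposition
\ref{prop: crucial} (2). Proposition \ref{prop: principle} gives
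$\xi=\mathrm{pr}(\xi)\in Z_\Theta$. This contradicts Proposition
\ref{prop: crucial} (1), and proves the theorem for totally imaginary fields.

In general, put $K':=K(i)$. Let $f^*$ be the base change to $K'$ and $f_*$ its
adjoint. Since $(f_*M')_\sigma=\bigoplus_{\sigma'\mid\sigma}M'_{\sigma'}$, we have
\[
	\Hom(f^*\fre_K,M')=E_K(f_*M')=E_{K'}(M')
\]
for $M'\in\cP(K')_\bbC$. Hence $f^*\fre_K=\fre_{K'}$, and $f^*$ takes the morphism
\eqref{eq: action} for $H$ to that for $f^*H$. Every $H'\in\cM(K')$ is a direct
summand of $f^*f_*H'$. Thus if $\Theta$ lies in all the kernels over $K$, then
$f^*\Theta$ lies in all the kernels over $K'$, and so $\Theta=0$.
\end{proof}

\section{The realization of mixed $\bbR$-Hodge structures}\label{section: realization}

In this section, a variety is a reduced separated scheme of finite type, which may
be reducible. Fix $n\geq1$. Let $\Sigma_{\mathrm{all}}$ be the set of
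$(p,q)\in\bbZ^2$ with $0\le p,q\le n$. Let $\Sigma_{\mathrm{proj}}$ and
$\Sigma_{\mathrm{sm}}$ be its subsets defined by $p+q\le n$ and by $p+q\geq n$.

\begin{theorem}\label{thm: realization}
For a mixed $\bbR$-Hodge structure $V$, the following are equivalent.
\begin{enumerate}
\item The types of $V$ lie in $\Sigma_{\mathrm{all}}$ (resp.\
$\Sigma_{\mathrm{proj}}$, $\Sigma_{\mathrm{sm}}$).
\item $V$ is a subobject of $H^n(X,\bbR)$ for a complex variety (resp.\ projective
variety, smooth variety) $X$.
\item $V$ is a quotient of $H^n(X,\bbR)$ for such an $X$.
\end{enumerate}
In (2) and (3), one may take $X$ of dimension $n$ and defined over $\bbQ(i)$.
\end{theorem}

By \cite[8.2.4]{D1}, each of (2) and (3) implies (1). For the converse, we will
find large injective objects in the cohomology of general members of a family. Let
$\Sigma$ be one of the three sets. For $x,x'\in\bbZ^2$, we write $x'<x$ if both
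coordinates of $x'$ are smaller than those of $x$.

\subsection{Injective objects}

We use the following criterion.

\begin{lemma}\label{lem: injective}
Let $H$ be a mixed $\bbR$-Hodge structure with types in $\Sigma$, and put
$G:=\Gr H_\bbC$. Suppose that for every $x\in\Sigma$, the map
\begin{equation}\label{eq: outgoing}
	\delta:G^x\longrightarrow\bigoplus_{x'<x}G^{x'}
\end{equation}
is surjective, with kernel of dimension $\geq k$. Then any mixed $\bbR$-Hodge
structure $V$ of dimension $\le k$ with types in $\Sigma$ embeds in $H$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop: Deligne}, mixed $\bbC$-Hodge structures with types in
$\Sigma$ are the representations of the quiver with vertex set $\Sigma$ and one
arrow $x\to x'$ whenever $x'<x$. The kernel and the cokernel of \eqref{eq: outgoing}
are the groups $\Hom$ and $\Ext^1$ from the simple object at $x$ to $H_\bbC$. Hence
$H_\bbC$ is injective in this category, and the socle of $V_\bbC$ embeds in it. Any
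extension of this embedding to $V_\bbC$ is injective. The injective maps therefore
form a nonempty Zariski open subset of $\Hom(V_\bbC,H_\bbC)=\Hom(V,H)\otimes\bbC$,
and this subset has a real point.
\end{proof}

\subsection{Arrangements on double covers}

Fix rational hyperplanes in general position in $\bbP^n$, indexed by a finite set
$A\sqcup B$. We consider pairs $\tau=(I,J)$ with $I\subset A$, $J\subset B$ and
$m(\tau):=n-|I|-|J|\geq0$. We write $(I,J)\geq(I',J')$ if $I\supset I'$ and
$J\subset J'$. Let $L_\tau$ be the intersection of the hyperplanes indexed by
$I\sqcup J$.

Let $d$ be a large integer. For a form $f$ of degree $2d$, let $Y\to\bbP^n$ be the
double cover $v^2=f$, and let $Y_\tau$ be the preimage of $L_\tau$. The forms for
which $Y_\tau$ is not smooth make up an irreducible hypersurface $\Delta_\tau$, and
these hypersurfaces are distinct. Let $S$ be their complement in the vector space of
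all forms. Let $Y_A$ and $Y_B$ be the preimages of the unions of the hyperplanes in
$A$ and in $B$. On $S$ we have the variations
\[
	\cH=\cH(A,B):=H^n(Y\setminus Y_A,\,Y_B\setminus Y_A)^-,\qquad
	\cV_\tau:=H^{m(\tau)}(Y_\tau)^-(-|I|),
\]
where the minus sign denotes the anti-invariant part. The variation $\cV_\tau$ is
pure of weight $n+|I|-|J|$.

Put $m=m(\tau)$. By the residue calculus (see \cite[\S4]{CT}), the Hodge number
$h^{m-q,q}$ of $H^m(Y_\tau)^-$ is the number of points of $\{1,\ldots,2d-1\}^{m+1}$
whose coordinates have sum $(2q+1)d$. Hence there are constants $c_1,c_2>0$,
depending only on $n$, such that
\begin{equation}\label{eq: sizes}
	c_1d^m\le\dim\cV_\tau^{\,|I|+m-q,\,|I|+q}\le\dim\cV_\tau\le c_2d^m
	\qquad(0\le q\le m)
\end{equation}
for large $d$. No other types occur in $\cV_\tau$.

\begin{proposition}\label{prop: monodromy}
We have $\Gr\cH=\bigoplus_\tau\cV_\tau$, and $\frn(\cH)$ contains
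$\Hom(\cV_\tau,\cV_{\tau'})$ whenever $\tau>\tau'$.
\end{proposition}

\begin{proof}
The anti-invariant cohomology of $Y_\tau$ is concentrated in the middle degree. We
add the hyperplanes one at a time, using the Gysin sequence for those in $A$ and the
sequence of a pair for those in $B$. By induction, all the anti-invariant groups
which occur lie in the middle degree, and all these sequences are short exact. This
gives the first assertion. Suppose that $\tau^+$ is obtained from $\tau$ by adding
one hyperplane. Applying the sequences to all the other hyperplanes, we see that
$\cH$ has a subquotient which is a Tate twist of the middle term of
\begin{equation}\label{eq: two step}
	0\to H^m(Y_\tau)^-\to H^m(Y_\tau\setminus Y_{\tau^+})^-\to H^{m-1}(Y_{\tau^+})^-(-1)\to0
\end{equation}
or of its dual, where $m=m(\tau)$.

We next recall the monodromy of $\cV_\tau$. If $m=0$, it is a nontrivial character.
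Let $m\geq1$, let $f$ be general, and let $U\subset Y_\tau$ be the complement of the
preimage of a hyperplane $l=0$ of $L_\tau$. Then $U$ is an affine hypersurface
$v^2=g$. The weighted leading form of $v^2-g$ has an isolated singularity, so
$H_m(U)=H_m(U)^-$ is spanned by the vanishing cycles of the pencil $f+tl^{2d}$ (see
\cite{Bro}). Their images span $H_m(Y_\tau)^-$. These images are conjugate up to
sign, since $\Delta_\tau$ is irreducible. Hence they are nonzero, and the
Picard--Lefschetz formula shows that $\cV_\tau$ is absolutely irreducible and
nontrivial (compare \cite[\S3]{CT}).

The same formula shows that a class in $H^m(U)$ invariant along the pencil vanishes
on all the vanishing cycles, and so is zero. If we take for $l$ the equation of the
added hyperplane, then $Y_{\tau^+}$ is constant along the pencil. Hence
\eqref{eq: two step} does not split as a sequence of local systems.

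The group $\pi_1(S)$ is generated by the meridians of the $\Delta_\tau$, and those
of $\Delta_\tau$ act trivially on $\cV_{\tau'}$ for $\tau'\neq\tau$. Therefore
$\Hom(\cV_\tau,\cV_{\tau'})$ is an exterior product of irreducible representations
for $\tau\neq\tau'$. It is irreducible, and its isomorphism class determines
$\{\tau,\tau'\}$. Thus $\Gr_{-1}\End\cH$ is multiplicity free, and $\frn(\cH)_{-1}$
is a sum of some of its constituents. Since $\Gamma/\Gamma_u$ is reductive,
$\Gamma_u$ acts nontrivially on the nonsplit subquotients found above. Hence
$\frn(\cH)$ contains $\Hom(\cV_\tau,\cV_{\tau'})$ whenever $\tau>\tau'$ and the
weights differ by one. Any $\tau>\tau'$ are joined by a chain of such steps, in which
we first shrink $I$ and then enlarge $J$. The assertion follows by taking
commutators.
\end{proof}

\subsection{Proof of Theorem \ref{thm: realization}}

Suppose that $V\neq0$ has types in $\Sigma$, and put $k:=\dim V$. We take
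$B=\emptyset$ if $\Sigma=\Sigma_{\mathrm{sm}}$, and $|B|=n+k$ otherwise. We then
choose $d$ so large that
\begin{equation}\label{eq: choice}
	2^{|B|}c_2d^{m-1}+k\le c_1d^m\qquad(1\le m\le n).
\end{equation}
Finally we take $A=\emptyset$ if $\Sigma=\Sigma_{\mathrm{proj}}$, and otherwise we
take $|A|$ sufficiently large in terms of $n$, $k$ and $d$. The types of $\cH$ then
lie in $\Sigma$. Let $G$ be the graded complex fiber of $\cH$ at a base point.

\begin{lemma}\label{lem: matching}
There exists $\xi\in\frn(\cH)\cap\End(G)^{<0}$ such that for every $x\in\Sigma$, the
map $\xi:G^x\to\bigoplus_{x'<x}G^{x'}$ is surjective, with kernel of dimension
$\geq k$.
\end{lemma}

\begin{proof}
Choose a basis of $G$ consisting of bihomogeneous vectors of the $\cV_\tau$. Fix
$x\in\Sigma$, of weight $w$. To each basis vector $b\in\cV_\tau$ of type $<x$, we
will assign a basis vector $b'\in\cV_{\tau'}$ of type $x$ with $\tau'>\tau$. We will
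do this injectively, leaving at least $k$ vectors of type $x$ unused. We may then
define $\xi$ on $G^x$ by $\xi(b')=b$, and by zero on the unused vectors. Proposition
\ref{prop: monodromy} shows that the resulting $\xi$ lies in $\frn(\cH)$. Write
$\tau=(I,J)$.

We first treat the vectors with $w\le n+|I|$. Since $w$ exceeds the weight of $b$,
there is $J'\subsetneq J$ such that $\tau':=(I,J')$ has weight $w$. Both coordinates
of $x$ exceed $|I|$, so the type $x$ occurs in $\cV_{\tau'}$. By \eqref{eq: sizes},
at most $2^{|B|}c_2d^{m(\tau')-1}$ vectors are sent to a given $\cV_{\tau'}$, and
none if $m(\tau')=0$. By \eqref{eq: choice}, we can make these assignments
injectively. Afterwards, every $\cV_{\tau'}$ in which $x$ occurs has an unused vector
of type $x$, and it has at least $k$ of them if $m(\tau')\geq1$.

If $w\le n$, then all vectors have been treated. The pieces $\cV_{(\emptyset,J')}$
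with $|J'|=n-w$ contain at least $k$ unused vectors. For $w\geq1$ we have just seen
this, and for $w=0$ there are $\binom{n+k}{n}\geq k$ such pieces.

If $w>n$, it remains to treat the vectors with $w>n+|I|$. The type $x$ occurs in
$\cV_{(I',\emptyset)}$ whenever $|I'|=w-n$, because both coordinates of $x$ are
$\le n$. It suffices to choose such a set $I'\supsetneq I$ for each $b$, with
distinct vectors getting distinct sets. Each $b$ admits at least $|A|-n$ choices, and
each $I'$ is admissible for at most $2^{n+|B|}c_2d^n$ vectors. For large $|A|$, the
choice is therefore possible by Hall's marriage theorem. There are $O(|A|^{w-n-1})$
vectors $b$ and $\binom{|A|}{w-n}$ sets $I'$, so at least $k$ sets remain unused.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: realization}]
Let $Z\subset\Omega$ be the set where \eqref{eq: outgoing} fails to be surjective for
some $x\in\Sigma$. It is homogeneous and Zariski closed. By Lemma \ref{lem: matching}
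and Proposition \ref{prop: principle}, it does not contain the image of $\wt S$.
Hence all the maps \eqref{eq: outgoing} are surjective for $f$ in a nonempty open
subset of $S(\bbC)$. We choose such an $f$ with coefficients in $\bbQ(i)$. The
dimensions of the kernels are determined by the Hodge numbers, so they are $\geq k$.
By Lemma \ref{lem: injective}, $V$ embeds in $\cH(A,B)_f$.

Poincar\'e duality gives $\cH(A,B)^\vee(-n)\cong\cH(B,A)$ (see \cite[\S2.4]{HM}). The
operation $V\mapsto V^\vee(-n)$ preserves $\Sigma_{\mathrm{all}}$ and exchanges
$\Sigma_{\mathrm{proj}}$ with $\Sigma_{\mathrm{sm}}$. Applying the above to
$V^\vee(-n)$, we see that $V$ is also a quotient of some $\cH(A,B)_f$. In both cases
$A=\emptyset$ if $\Sigma=\Sigma_{\mathrm{proj}}$, and $B=\emptyset$ if
$\Sigma=\Sigma_{\mathrm{sm}}$.

It remains to realize $\cH(A,B)_f$ as a direct summand of $H^n(X)$. Put
$U:=Y\setminus Y_A$. If $B=\emptyset$, we take the smooth variety $X=U$. Otherwise let
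$h$ be the product of the equations of the hyperplanes in $B$. Let $X$ be the
hypersurface $s(s-h)=0$ in the total space of $\mathcal O(|B|)$ over $U$, where $s$
is the tautological section. It consists of two copies of $U$ glued along
$Y_B\cap U$, and it is projective if $A=\emptyset$. The projection retracts $X$ onto
one copy, so that $H^n(X)=H^n(U)\oplus H^n(U,Y_B\cap U)$.
\end{proof}

\subsection{Direct summands}

We finally show that Griffiths transversality does restrict direct summands, even
with real coefficients.

\begin{proposition}\label{prop: summand}
There is a mixed $\bbR$-Hodge structure of dimension $3$, with types $(0,0)$, $(2,2)$
and $(4,4)$, which is not a direct summand of the cohomology of any complex variety.
\end{proposition}

\begin{proof}
Such a structure is given by the three components $\delta_{42}$, $\delta_{20}$,
$\delta_{40}$ of $\delta$, which are arbitrary purely imaginary numbers in a real basis
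\cite{D3}. The ratio $\delta_{40}/(\delta_{42}\delta_{20})$ is an invariant, so there
are uncountably many isomorphism classes. We show that only countably many occur as
direct summands.

By spreading out, any $H^j(X,\bbR)$ is a fiber of one of countably many variations
$\cH$ over smooth bases $S$. For one of these, consider the pairs $(z,\varepsilon)$,
where $z\in\wt S$ and $\varepsilon$ is an idempotent endomorphism of the mixed
$\bbR$-Hodge structure $\cH_z$. They form a real analytic set, which is a countable
union of connected manifolds. Along a smooth path in one of these manifolds, the images
$V$ of $\varepsilon$ have constant Hodge numbers. They form a real vector bundle with
the connection $\varepsilon\circ\nabla$, where $\nabla$ is the flat connection. This
connection preserves $W$ and maps $F^pV$ into $F^{p-1}V$. If $V$ has the given types,
then $F^{p-1}V=F^pV$ for even $p$, so $F$ is parallel. Hence the isomorphism class of
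$V$ is constant on each of our countably many manifolds.
\end{proof}

\end{document}
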